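# Minimum ratio cycles in almost-linear time, and two-variable inequalities in Õ(mn) time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give faster strongly polynomial algorithms for deterministic Markov decision processes (DMDPs) under both standard criteria. For average cost, we find a minimum cost-to-time ratio cycle, and in particular a minimum mean cycle, in expected time $m^{1+o(1)}$ for arbitrary real inputs. This improves Karp's $O(mn)$ bound from 1978. For discounted cost, we solve DMDPs with arbitrary discount factors, and more generally systems with two variables per inequality, in $\tilde O(mn)$ time and near-linear space. The same time bound holds for discounted all-pairs shortest paths, answering questions of Madani, Thorup and Zwick and of Karczmarz.

## 1. Results

Input graphs are directed, with $n$ vertices, $m$ edges and no isolated vertices. Loops and parallel edges are allowed. Input numbers are arbitrary reals. As in [Kar22], running time counts arithmetic operations and comparisons, and no bound depends on the magnitudes of the numbers. The notation $\tilde O$ hides factors polylogarithmic in $m$.

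### Average cost

Each edge has a cost $c_e$ and a time $\tau_e$, and every cycle has positive total time. The *minimum ratio cycle* problem asks for a cycle $C$ minimizing $c(C)/\tau(C)$. The case $\tau\equiv1$ is the *minimum mean cycle* problem. Solving it in each strong component solves the average-cost DMDP, since each state should move to the best cycle it can reach.

The best strongly polynomial bounds we know of are:

- $O(mn)$ for minimum mean cycle, due to Karp [Karp78];
- $\tilde O(mn+n^{3/2}m^{3/4})$ for minimum ratio cycle, due to Bringmann, Hansen and Krinninger [BHK17] and derandomized in [KS21]. For dense graphs, [BHK17] also gives $n^3/2^{\Omega(\sqrt{\log n})}$.

Near-linear time is known for minimum mean cycle with integer weights, with a logarithmic dependence on their magnitude [BCF23].

Following Fineman [Fin24], Hair, Li, Li and Zhang [HLLZ26a] recently solved real-weighted single-source shortest paths in $m^{1+o(1)}$ time. This tests one candidate ratio, but binary search over the reals need not terminate. The usual remedy, Megiddo's parametric search [Meg83a], needs a parallel algorithm of low depth. Known work-efficient parallel shortest path algorithms have polynomial depth; see [HLLZ26b].

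**Theorem 1.** A Las Vegas algorithm finds a minimum ratio cycle in expected time $m^{1+o(1)}$.

The main tool is Theorem 5. It performs parametric search on shortest paths with almost-linear work and $m^{o(1)}$ oracle calls, without using a parallel shortest path algorithm.

### Discounted cost and two-variable inequalities

A *2VPI system* consists of $m$ linear inequalities in $n$ variables, with at most two variables in each. It is *monotone* if it has the form

$$x_u\le f_e(x_v):=c_e+\gamma_ex_v\qquad(e=uv\in E,\ \gamma_e>0).\tag{1}$$

A discounted DMDP is the case where all $\gamma_e<1$ and every vertex has an outgoing edge. Its optimal values form the pointwise maximal solution of (1).

Megiddo [Meg83b] gave the first strongly polynomial algorithm for 2VPI feasibility. Later bounds are $O(mn^2\log m)$ [HN94] and, with randomization, $\tilde O(mn+n^3)$ [CM94]. The best previous bound, also for DMDPs with arbitrary discounts, is Karczmarz's $\tilde O(mn+n^{3/2}m^{3/4})$ time with $\tilde O(n^{3/2}m^{1/4})+O(m)$ space [Kar22]. For DMDPs with a uniform discount, $O(mn)$ time was known [MTZ10].

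**Theorem 2.** A randomized algorithm solves 2VPI systems in $\tilde O(mn)$ time and $O(m+n\log n)$ space. Any solution it returns is correct, and it declares a feasible system infeasible with probability at most $n^{-c}$, for any chosen constant $c$. For feasible monotone systems it finds the pointwise maximal solution with high probability. For discounted DMDPs it is Las Vegas.

*Discounted all-pairs shortest paths* asks, for all $s,t$, for the infimum $\delta(s,t)$ of $\sum_i c_{e_i}\prod_{j<i}\gamma_{e_j}$ over all walks $e_1\cdots e_k$ from $s$ to $t$. Here $\gamma_e\in(0,1)$. The previous bounds were $\tilde O(n^{3/2}m^{3/4})$ for a uniform discount and $O(mn^2)$ in general [Kar22]. Madani, Thorup and Zwick asked for $\tilde O(mn)$ in the uniform case, and Karczmarz asked for $o(mn^2)$ in general.

**Theorem 3.** Discounted all-pairs shortest paths can be solved in expected time $\tilde O(mn)$ for arbitrary discounts. For a uniform discount, deterministic time $O(mn+n^2\log n)$ suffices.

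We do not obtain almost-linear time for the discounted problems, and Theorem 2 does not produce a certificate of infeasibility.

## 2. Tools

A weighted graph is *feasible* if it has no negative cycle. Equivalently, it has a *potential*: a vector $\pi$ for which all *reduced weights* $w_{uv}+\pi_u-\pi_v$ are nonnegative. We use three known results.

**(F1)** [HLLZ26a] A Las Vegas algorithm finds a potential in a real-weighted graph, or reports that the graph is infeasible, in expected time $m^{1+o(1)}$.

**(F2)** [BNW22] Given nonnegative integer edge lengths $\omega$ and a positive integer $\Delta$, one can delete a random set of edges in near-linear time so that:

- any two vertices in the same remaining strong component are at distance at most $\Delta$ in the original graph;
- each edge $e$ is deleted with probability $O(\omega_e\log^2n/\Delta+n^{-10})$.

We call this a *$\Delta$-decomposition*.

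**(F3)** [Gus80] Suppose the edge weights are affine in $\lambda$ and nonnegative on an interval. On that interval, each finite distance is a concave function of $\lambda$ with $2^{O(\log^2m)}$ affine pieces. (Doubling the number of edges allowed on a walk multiplies the number of pieces by at most $2n$.)

### Parametric search

There is a hidden number $\lambda^*$, and we maintain an interval with $a\le\lambda^*<b$. A *query* at $\xi\in(a,b)$ tells us whether $\lambda^*<\xi$, and we replace $b$ or $a$ by $\xi$ accordingly. A function is *resolved* if it is affine, or identically $+\infty$, on the current interval $[a,b]$.

Given $N$ affine functions, binary search among their roots makes the sign of each constant on $(a,b)$. This takes $O(\log N)$ queries. As in [Meg83a], polylogarithmically many such rounds let us:

- sort affine functions;
- resolve the minima of explicit lists of affine functions;
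- compute integers $\lceil f_i/g\rceil$, truncated to a polynomial range, for affine $f_i$ and $g>0$.

Each task takes near-linear time and polylogarithmically many queries. Its outcome is valid for all $\lambda\in(a,b)$.

**Lemma 4.** Suppose we can evaluate $N$ concave piecewise affine functions at any point, and have a subroutine that resolves any chosen one of them. Then we can resolve all of them with $O(\log N)$ expected subroutine calls and evaluations of the whole family.

*Proof.* A concave function is affine on $[a,b]$ exactly when its value at the midpoint is the average of its values at the ends. So we can list the unresolved functions. Repeatedly resolve a uniformly random one.

For each function, consider its piece immediately to the right of $\lambda^*$. The function is unresolved exactly when an endpoint of this piece lies in $(a,b)$. Let $\Phi\le2N$ count these endpoints with multiplicity.

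Suppose $g\ge\Phi/2$ of them are left endpoints; the other case is symmetric. At most $2g$ functions are unresolved. With probability at least $1/4$, we therefore choose one of the $\lceil g/2\rceil$ functions with the largest left endpoints. Resolving it removes at least $g/2\ge\Phi/4$ endpoints from $(a,b)$. ∎

## 3. Parametric shortest paths

**Theorem 5.** Let $G$ have affine edge weights that are nonnegative on $[a,b]$, and let $s$ be a vertex. All distances $d(s,v)$ can be resolved in expected time $m^{1+o(1)}$ with $m^{o(1)}$ expected queries.

We cover the graph by smaller blocks so that shortest paths rarely change blocks. In each block we resolve the distances to and from a few random vertices. After that, any further distance computation in the block reduces to a far smaller instance, because few vertices offer a better route than all the sampled ones. This use of sampling resembles Fineman's betweenness reduction [Fin24]. By (F3), it works for all $\lambda$ at once.

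Call a graph *normal* if its in-degrees and out-degrees are at most 2 and every cycle has positive weight on $(a,b)$. To normalize a graph, contract the strong components formed by identically zero edges and discard loops. Then replace each vertex by a zero-weight path that first collects its incoming edges and then emits its outgoing edges. This preserves distances and increases the size by a constant factor. Subgraphs of normal graphs are normal.

### 3.1 Covering by smaller blocks

A path *splits into $k$ parts* over a family of vertex sets if deleting $k-1$ of its edges leaves subpaths that each lie within one of the sets.

**Lemma 6.** Let $H$ be normal with $h\ge3$ vertices. In expected time $\tilde O(h)$, with polylogarithmically many queries, we can cover its vertices by four random sets of size at most $h/2$ with the following property.

Fix $\lambda_0$ and a simple path $P$ that is shortest at $\lambda_0$. Let $Z$ be the least number of parts into which $P$ splits, or $Z=0$ if $\lambda_0\notin(a,b)$ afterwards. Then $\mathbb E Z=O(\log^2h)$.

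*Proof.* Suppose first that no strong component has more than $h/2$ vertices. List the components in topological order, and take the first one at which the running total exceeds $h/2$. This component, the vertices before it, and the vertices after it form three sets of size at most $h/2$. Every path splits into at most three parts over them.

Otherwise, sort the edge weights. Let $\theta$ be the least weight such that the edges of weight at most $\theta$ form a strong component with more than $h/2$ vertices. Normality gives $\theta>0$. Compute the integer lengths

$$\omega_e=\min\{\lceil hw_e/\theta\rceil,\ h^3\}.$$

For a vertex $z$, let $\rho(z)$ be the least $\rho$ for which

$$C=\{v: d_\omega(z,v)\le\rho\text{ and }d_\omega(v,z)\le\rho\}$$

has more than $h/2$ vertices. Since $\omega_e<h$ implies $w_e<\theta$, we always have $\rho(z)\ge h$.

Repeat the following trial. Choose $z$ uniformly and compute $\rho=\rho(z)$ and $C$. If $\rho\le h^2$, compute a $(\rho-1)$-decomposition, and accept if no remaining strong component has more than $h/2$ vertices. On acceptance, output $V(H)\setminus C$ and the three sets given by the first paragraph for the remaining graph.

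Let $\rho_0$ be the least $d_\omega$-diameter of a set of more than $h/2$ vertices. The choice of $\theta$ gives $\rho_0\le h^2$. With probability more than $1/2$, the vertex $z$ lies in a fixed set attaining $\rho_0$. Then $\rho\le\rho_0$, so the trial must accept. There are thus at most two trials in expectation.

Assume $\lambda_0\in(a,b)$, and consider a trial with $\rho\le h^2$. If $P$ avoids $C$, it needs only one part. Otherwise let $Q$ be its subpath from its first to its last vertex in $C$.

The ends of $Q$ are joined by a path of $\omega$-length at most $2\rho<h^3$, and no length on that path was truncated. Since $Q$ is shortest at $\lambda_0$, we get $h\,w(Q)/\theta\le2\rho$ there. Hence $\omega(Q)\le2\rho+h\le3\rho$.

By (F2), the trial deletes $O(\log^2h)$ edges of $Q$ in expectation. The same bound holds for the sum over all trials. If the accepted trial deletes $k$ edges of $Q$, then $P$ splits into at most $2+3(k+1)$ parts. ∎

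### 3.2 Proof of Theorem 5

By Lemma 4, it suffices to resolve one distance $d(s,t)$. Let $M$ be the size of the original normalized graph, which we may assume is large. Throughout the recursion, fix

$$L=\log_2M,\qquad \kappa=\lceil L^{1/3}\rceil,\qquad K=2^{\lceil L^{2/3}\rceil},\qquad B=\lceil16(c_1L^2)^\kappa\rceil,$$

where $c_1L^2$ bounds the expectation in Lemma 6.

A recursive call normalizes its graph; let $n$ be the resulting number of vertices. If $n\le K$, run Bellman–Ford and resolve the minima in each round. Otherwise repeat the following *attempt* until the midpoint test shows that $d(s,t)$ is resolved.

**Step 1: blocks.** Apply Lemma 6 recursively to induced subgraphs, for at most $\kappa$ levels. This gives at most $4^\kappa$ *blocks*, each with at most $n/2^\kappa$ vertices.

Each part of a shortest path is shortest in the subgraph containing it. By conditioning on one level at a time, a fixed shortest path splits into at most $B/16$ parts in expectation, with the same convention about $\lambda_0$ as in Lemma 6.

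Write $d_H$ for distance inside block $H$. Put $D_0\equiv\infty$, and for $i=1,\dots,B$ define the following functions of $\lambda$:

$$o_i(s)=0,\qquad o_i(u)=\min_{e=u'u}\big(D_{i-1}(u')+w_e\big)\quad(u\ne s),$$

$$D_{i,H}(v)=\min_{u\in H}\big(o_i(u)+d_H(u,v)\big),\qquad D_i(v)=\min_{H\ni v}D_{i,H}(v).$$

Then $D_B(t)\ge d(s,t)$. Also, $D_B(t)$ is at most the weight of every $s$–$t$ path that splits into at most $B$ parts. The rest of the attempt resolves $D_B(t)$.

**Step 2: waypoints.** In each block $H$, sample a set $X_H$ of $\lceil c_2KL^2\rceil$ *waypoints*, uniformly with replacement, where $c_2$ is a large constant.

Resolve $d_H(x,u)$ and $d_H(u,x)$ for all blocks $H$, all $x\in X_H$ and all $u\in H$. Use a single application of Lemma 4, with Dijkstra's algorithm for evaluation and recursion as the subroutine. This takes $O(L)$ expected recursive calls in total.

**Step 3: propagation.** For $i=1,\dots,B$, first resolve the functions $o_i(u)$. Next resolve $D_{i,H}(x)$ for all waypoints $x\in X_H$, and then

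$$\ell_{H,v}=\min_{x\in X_H}\big(D_{i,H}(x)+d_H(x,v)\big).$$

When its turn comes, each of these is a minimum of explicit affine functions.

Now use Lemma 4 to resolve all the functions $D_{i,H}(v)$, and then resolve their minima $D_i(v)$. Evaluation takes one run of Dijkstra's algorithm per block. The subroutine for a single $D_{i,H}(v)$ is:

1. Use Dijkstra's algorithm to compute
$$Y=\{y\in H: D_{i,H}(y)+d_H(y,v)<\ell_{H,v}\text{ at }\lambda=a\text{ or at }\lambda=b\}.$$
2. If $|Y|>2n/K$, abandon the attempt.
3. Add to $H[Y]$ a source, joined to each $u\in Y$ by an edge of weight $o_i(u)$ if this is finite. Recursively resolve its distance $d'$ to $v$, taking $d'=\infty$ if $v\notin Y$.
4. Resolve $\min\{d',\ell_{H,v}\}$.

We claim that $D_{i,H}(v)=\min\{d',\ell_{H,v}\}$ on $[a,b]$, so the subroutine is correct. Both terms are at least $D_{i,H}(v)$.

Suppose $D_{i,H}(v)<\ell_{H,v}$ at some $\lambda$. Every vertex $y$ on a path attaining $D_{i,H}(v)$ then satisfies $D_{i,H}(y)+d_H(y,v)<\ell_{H,v}$ at $\lambda$. The left side is concave and the right side is resolved, so the inequality also holds at $a$ or at $b$. The path therefore lies in $Y$, which proves the claim.

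**An attempt is abandoned with probability at most $1/4$.** Condition on Step 1. The functions $D_{i,H}(y)$ do not depend on the waypoints. They are distances in a layered graph of size $O(B4^\kappa n)=M^{O(1)}$.

By (F3), the functions $D_{i,H}(y)+d_H(y,v)$ have $2^{O(L^2)}$ pieces in total. They therefore occur in $2^{O(L^2)}$ different orders as $\lambda$ varies. So, over all $i,H,v,\lambda$ and all $\zeta\in\mathbb R\cup\{\infty\}$, there are only $2^{O(L^2)}$ sets of the form

$$\{y\in H: D_{i,H}(y)+d_H(y,v)<\zeta\text{ at }\lambda\}.$$

A set of at least $n/K$ vertices of $H$ misses $X_H$ with probability at most $e^{-c_2L^2}$. For large $c_2$, with probability at least $3/4$, every set of this form that misses $X_H$ has fewer than $n/K$ vertices.

Each $Y$ is a union of two sets of this form. It contains no waypoint, by the definition of $\ell_{H,v}$. In the event above, therefore, the attempt is never abandoned.

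**An attempt succeeds with probability at least $1/2$.** Consider the piece of $d(s,t)$ immediately to the right of $\lambda^*$. At each of its at most two breakpoints, fix simple paths representing the two pieces that meet there. Both paths are shortest at that breakpoint.

Suppose the attempt finishes with $d(s,t)$ unresolved. Then one of these breakpoints, $\beta$, still lies in $(a,b)$. If both of its paths split into at most $B$ parts, then $D_B(t)=d(s,t)$ near $\beta$. This is impossible, because $D_B(t)$ is resolved.

So one of at most four fixed paths needs more than $B$ parts while its breakpoint remains in $(a,b)$. By Markov's inequality, this has probability at most $4/16$.

**Cost.** Let $N(n)$ bound the expected number of calls in the recursion tree. We have $N(n)=1$ for $n\le K$. Otherwise, for an absolute constant $c$,

$$N(n)\le1+cL\,N(cn/2^\kappa)+cBL\,N(cn/K).$$

Take $\varepsilon=c_3(\log L)/L^{1/3}$ for a large constant $c_3$. Since $\log B=O(L^{1/3}\log L)$, both $cL(c/2^\kappa)^\varepsilon$ and $cBL(c/K)^\varepsilon$ are at most $1/3$. Induction gives $N(n)\le n^\varepsilon$.

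Apart from recursion, a call uses $M\cdot(KB4^\kappa)^{O(1)}$ expected time and $(KB4^\kappa)^{O(1)}$ expected queries. The totals are $M\cdot2^{O(L^{2/3}\log L)}$ time and $2^{O(L^{2/3}\log L)}$ queries. ∎

## 4. Minimum ratio cycles

**Proposition 7.** Let $G$ have affine edge weights and be feasible at $a_0$, and let $b_0>a_0$. The largest $\lambda\in[a_0,b_0]$ at which $G$ is feasible can be found in expected time $m^{1+o(1)}$.

*Proof of Theorem 1 from Proposition 7.* Assume $G$ has a cycle. Use (F1) to replace the times by nonnegative reduced times, which preserves the time of every cycle. Let $\tau_{\min}$ be the least positive time, and put $b_0=-a_0=1+\sum_e|c_e|/\tau_{\min}$.

For the weights $c_e-\lambda\tau_e$, Proposition 7 returns the minimum ratio. Compute a potential at that value. The optimal cycles are exactly the cycles whose edges all have zero reduced weight. ∎

Theorem 5 does not apply directly, because $G$ has negative cycles at the upper end of the interval. We will keep a set of edges whose removal makes $G$ feasible, and repeatedly halve it. The proof combines decompositions as in [BNW22] with Tardos's idea of rounding and then discarding edges of large reduced weight [Tar85].

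### 4.1 The recursion

Split vertices as before so that in-degrees and out-degrees are at most 2. Let $M$ be the resulting size, again assumed large. Put

$$L=\log_2M,\qquad R=2^{\lceil\sqrt L\rceil},\qquad \Delta=\lceil c_4RL^2\rceil$$

for a large constant $c_4$. All recursive calls are on subgraphs and use the same $a_0,b_0$.

Consider a call on a graph $G$ with $n$ vertices. If $G$ is feasible at $b_0$, return $b_0$. Otherwise start with $[a,b]=[a_0,b_0]$, and let the hidden number $\lambda^*$ be the answer. The feasible values form a closed interval, so a query is one application of (F1). Note that $G$ is always infeasible at $b$.

We use two rules.

- **Stopping.** If we learn that $G$ is infeasible throughout $(a,b)$, then $\lambda^*=a$, and we return it.
- **Settling a subgraph $H$.** Recursively compute the answer $\mu\ge\lambda^*$ for $H$. If $G$ is feasible at $\mu$, return $\mu$. Otherwise set $b\leftarrow\min\{b,\mu\}$. Now $H$ is feasible throughout $[a,b]$.

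For any subgraph feasible throughout $[a,b]$, we can compute potentials at $a$ and $b$ and interpolate linearly. The reduced weights are then affine and nonnegative, so Theorem 5 applies.

If $n\le R^2$, simulate Bellman–Ford, fixing the outcome of every comparison on $(a,b)$. Its verdict is then the same throughout $(a,b)$, and it is "infeasible" near $b$. So we stop.

Otherwise, maintain a set $F$ of edges such that $G-F$ is feasible throughout $[a,b]$. Initially $F=E$. Put $\sigma=\lceil n/R\rceil$.

A *phase* replaces $F$ by a new set $F'$. It maintains a subgraph $W$ and a partition of the vertices into *clusters*, with no edge of $W$ between different clusters. Initially $F'=\emptyset$, $W=G$, and there is one cluster. The invariant is:

> (∗) For every $\lambda\in(a,b)$, every negative simple cycle of $G-F'$ lies in $W$.

Call a cluster *large* if it has more than $3\sigma$ vertices. While there is a large cluster $S$, compute a $\Delta$-decomposition of $W[S]$, giving length 1 to the edges of $F$ and length 0 to the others. There are two cases.

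- **Every resulting strong component misses at least $\sigma$ vertices of $S$.** We *split* $S$. Move the deleted edges from $W$ to $F'$, replace $S$ by the components, and remove from $W$ the edges between them. This preserves (∗).
- **Some component $C$ misses fewer than $\sigma$ vertices of $S$.** Discard the decomposition and run $\mathrm{Prune}(S,C)$, described below.

When no large cluster remains, settle $W[S]$ for every cluster $S$. By (∗) and continuity, $G-F'$ is now feasible throughout $[a,b]$. This ends the phase.

### 4.2 Pruning

For $z,v\in S$, let $p_z(v)$ be the least weight of a walk from $z$ to $v$ in $W[S]$ that uses edges of $F$ at most $\Delta$ times. Define $q_z(v)$ in the same way for walks from $v$ to $z$. Put

$$r_z(v)=p_z(v)+q_z(v),$$

and let $\rho_z$ be the $\sigma$-th largest value of $r_z(v)$ over $v\in S$. For $z\in C$, the function $r_z$ is finite on $C$, so $\rho_z$ is finite.

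$\mathrm{Prune}(S,C)$ has four steps. The outcome of every comparison is fixed on $(a,b)$ as in Section 2.

**Step 1.** Choose $z\in C$ uniformly and resolve all $p_z(v)$ and $q_z(v)$.

To do this, apply Theorem 5 to $\Delta+1$ layers of $W[S]-F$, and to the reverse graph. Consecutive layers are joined by copies of the edges of $W[S]$ in $F$, and by zero-weight edges between copies of the same vertex. Reduce all weights by an affine potential of $G-F$. Then add one large constant to every edge between layers, so that all weights are nonnegative.

Sort the values $r_z(v)$ and put $\rho=\rho_z$. If $\rho<0$, there is a negative closed walk, so stop.

**Step 2.** Let $T$ consist of the $\sigma$ vertices with the largest $r_z(v)$. Settle $W[T]$.

Put $\pi_v=p_z(v)$ for $v\in S\setminus T$. For $v\in T$, let $\pi_v$ be the minimum of $p_z(u)+w(P)$ over paths $P$ in $W[S]$ that start at some $u\notin T$, continue inside $T$, and end at $v$. Resolve these functions by Theorem 5, applied to $W[T]$ with an added source.

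If $\pi_v=\infty$, every cycle of $W$ through $v$ lies in $T$ and is nonnegative. Remove from $W$ the edges incident to such vertices.

**Step 3.** For each remaining edge $uv$ of $W[S]$, put $\bar w_{uv}=w_{uv}+\pi_u-\pi_v$. This is nonnegative if $v\in T$. If $v\notin T$ and $\bar w_{uv}<-\rho$, then

$$\pi_u+w_{uv}+q_z(v)=\bar w_{uv}+r_z(v)<0.$$

The left side is the weight of a closed walk through $z$, so stop.

Otherwise $\bar w\ge-\rho$ on every edge. An edge with $\bar w_e\ge n\rho$ then lies on no negative simple cycle of $W$. Remove all such edges. If $\rho=0$, no edges of $W[S]$ remain and pruning ends.

**Step 4.** Compute the integers $\omega_e=\lceil2n^2\bar w_e/\rho\rceil$, which lie in $[-2n^2,2n^3]$. Every closed walk $\Gamma$ in $W[S]$ satisfies

$$\omega(\Gamma)-|\Gamma|\ \le\ 2n^2\,w(\Gamma)/\rho\ \le\ \omega(\Gamma).\tag{2}$$

Apply (F1) to $\omega$. If there is a negative cycle, then (2) lets us stop. Otherwise we obtain reduced weights $\bar\omega\ge0$. Remove every edge with $\bar\omega_e\ge n$. By (2), such an edge lies on no negative simple cycle of $W$.

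All the removals preserve (∗).

**Lemma 8.** With probability at least $1/2$, pruning either returns $\lambda^*$ or guarantees that the next decomposition of $W[S]$ splits $S$.

*Proof.* Compare functions by their values immediately to the right of $\lambda^*$. These points always lie in $(a,b)$. All functions $r_{z'}$ and $\rho_{z'}$ below refer to the graph before pruning.

With probability at least $1/2$, at least half of the vertices $z'\in C$ satisfy $\rho_{z'}\ge\rho_z$. Assume this happens and that pruning does not return $\lambda^*$. Since $|C|>2\sigma$, there are more than $\sigma$ such vertices. If $\rho=0$, no edges remain and a split is certain, so suppose $\rho>0$.

Suppose the next decomposition has a component $C'$ missing fewer than $\sigma$ vertices of $S$. Then $C'$ contains a vertex $z'$ with $\rho_{z'}\ge\rho$.

For each $v\in C'$, the pruned graph has simple paths from $z'$ to $v$ and back, each with at most $\Delta$ edges of $F$. They form a closed walk with fewer than $2n$ edges, all having $\bar\omega_e<n$. By (2),

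$$r_{z'}(v)<\rho\le\rho_{z'}\qquad\text{for all }v\in C'.$$

But at least $\sigma$ vertices $v\in S$ have $r_{z'}(v)\ge\rho_{z'}$. This is a contradiction. ∎

### 4.3 Running time

The large clusters of a phase form a tree under splitting. Those without a large child are disjoint, so there are at most $R$ of them. There are fewer with two or more large children. Each cluster with exactly one large child loses at least $\sigma$ vertices to small clusters, so there are at most $R$ of those.

A phase therefore has at most $3R$ large clusters. By Lemma 8, each needs at most three decompositions in expectation. By (F2), and since $\sigma\ge R$,

$$\mathbb E|F'|\le O(R)\cdot\big(|F|L^2/\Delta+\sigma^{-9}\big)\le|F|/4+1/4\le|F|/2.$$

The set $F$ is never empty, because $G$ is infeasible at $b$. Hence the probability of completing $i$ phases without returning is at most $|E|/2^i$. The call returns after $O(L)$ phases in expectation.

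Apart from recursion, a phase applies Theorem 5 an expected $O(R)$ times, to graphs of size $O(\Delta n)$. Each query costs $n^{1+o(1)}$. The nonrecursive work of a call, including the base case, is thus $nM^{o(1)}$.

Each recursive subproblem has at most $3\sigma\le6n/R$ vertices. Their expected total size per phase is $n+O(R\sigma)=O(n)$. So the recursion has depth $O(\sqrt L)$, and its expected total size grows by a factor $O(L)$ per level. The total expected time is

$$M^{1+o(1)}L^{O(\sqrt L)}=M^{1+o(1)}.$$

This proves Proposition 7. ∎

## 5. Two variables per inequality

General 2VPI systems reduce to monotone systems in linear time, by doubling the variables and inequalities [HMNT93]. We therefore consider (1), writing one-variable inequalities as loops.

We analyze feasible inputs. On an arbitrary input, we cut the algorithm off at its resource bounds, check its output, and declare infeasibility if it has not produced a solution.

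For a walk $P$, let $f_P$ be the composition of its edge maps, and call its slope the *gain* of $P$. Let $x^*$ be the pointwise supremum of all solutions. We use two more known results about feasible systems.

**(F4)** [Sho81; Kar22, Theorem 2.1] The value $x_v^*$ is the minimum of $f_P(\phi_C)$, where $P$ is a simple path from $v$ to some $w$, $C$ is a simple cycle at $w$ of gain less than 1, and $\phi_C$ is the fixed point of $f_C$. An empty minimum is $\infty$.

**(F5)** [CM94, Proposition 5.2; Kar22, Lemma 5.2] Given a number $\xi_v$ for each $v$, one can decide for every $v$ whether $x^*_v<\xi_v$. The algorithm is Las Vegas, uses linear space, and takes $\tilde O(mn)$ time with high probability.

### 5.1 Preparation

We first reduce to the case where $x^*$ is finite. Let $U$ be the set of vertices that cannot reach a cycle of gain less than 1. Multiplicative Bellman–Ford finds $U$ in $O(mn)$ time. No edge leaves $U$, and by (F4), deleting $U$ does not change $x^*$ elsewhere.

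Any solution on $V\setminus U$ extends to $U$ as follows. For $u\in U$, compute the least gain $g_u>0$ of a walk starting at $u$, and substitute $x_u=g_u(\Lambda+\pi_u)$. The rescaled gains inside $U$ are at least 1. Edges of rescaled gain exactly 1 give difference constraints on $\pi$, which Bellman–Ford solves. Every other inequality involving $U$ holds for sufficiently large $\Lambda$.

So assume $x^*$ is finite. For the analysis, fix a minimizing cycle in (F4) for each vertex, and call this family $\mathcal C$. Since

$$x_v^*\le f_P(x_w^*)\le f_P(\phi_C)=x_v^*,$$

we have $x_w^*=\phi_C$. Thus every edge of every $C\in\mathcal C$ is tight at $x^*$.

It suffices to find a vector $y\ge x^*$, possibly with infinite entries, that equals $x^*$ at some vertex of each cycle in $\mathcal C$. We then obtain $x^*$ by $2n$ applications of the Bellman–Ford operator

$$(T_0y)_u=\min\Big\{y_u,\ \min_{e=uv}f_e(y_v)\Big\}.$$

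Put $L=\lceil\log_2n\rceil+1$. Choose nested random sets $V=S_0\supseteq\dots\supseteq S_L$, in which each vertex independently belongs to $S_j$ with probability $\min\{1,c_5L^2/2^j\}$, for a large constant $c_5$. With high probability $|S_j|=O(nL^2/2^j)$.

Such hub sets are standard [UY91, KS21, Kar22]. The new step is to find all the best hub-to-hub walks without enumerating triples of vertices.

### 5.2 Doubling the length of walks

For each vertex $t$, maintain an open interval $I_t=(a_t,b_t)$ with $a_t\le x_t^*<b_t$, initially the whole line. One call to (F5) makes one query for every vertex. We work in stages $0,\dots,L$, and write $I^j_t=(a_t^j,b_t^j)$ for the interval at the end of stage $j$.

Let $\Pi_j$ replace $y_w$ by $\infty$ unless $w\in S_j$ and $y_w<b_w^j$. Define

$$T_{j+1}=T_j\Pi_jT_j.$$

Applying $T_j$ takes $O(2^jm)$ time. These operators are monotone and commute with pointwise minima.

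Let $A_j(u,t)(\xi)$ be coordinate $u$ of $T_jy$, where $y_t=\xi$ and all other entries of $y$ are infinite. Each finite value equals $f_P(\xi)$ for some walk $P$ from $u$ to $t$. In particular, it exceeds $x_u^*$ whenever $\xi>x_t^*$. We also have

$$A_{j+1}(u,t)(\xi)=\min\big\{A_j(u,w)\big(A_j(w,t)(\xi)\big):\ w\in S_j,\ A_j(w,t)(\xi)<b_w^j\big\}.\tag{3}$$

**Lemma 9.** With high probability, in $\tilde O(mn)$ time and $O(m+n\log n)$ space, we can ensure the following. For all $j$, all $t\in S_j$ and all $u$, the function $A_j(u,t)$ is affine or identically infinite on $I_t^j$.

*Proof.* In stage 0, compute the lower envelopes of parallel edges, including the identity map when $u=t$. Then binary search among their breakpoints, for all $t$ simultaneously.

In stage $j+1$, process all $t\in S_{j+1}$ simultaneously. We can evaluate the operators arbitrarily close to either end of $I_t$, even an infinite end, by carrying affine functions as labels and comparing them lexicographically.

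First compute the lines $A_j(w,t)$ for $w\in S_j$. By binary search, shrink $I_t$ until none of them takes the value $a_w^j$ or $b_w^j$ on $I_t$. Immediately to the right of $x_t^*$, the line for $w$ exceeds $a_w^j$. So it either stays above $b_w^j$ or maps $I_t$ into $I_w^j$.

By (3) and induction, $A_{j+1}(u,t)$ is now the lower envelope on $I_t$ of a family of lines, with at most one line for each $w\in S_j$.

We never list these lines. For $X\subseteq S_j$, call the envelope of the lines with $w\in X$ the *$X$-envelope*. Restricting $\Pi_j$ to $X$ gives the first and last lines of the $X$-envelope on $I_t$, for all $u$ at once, in $O(2^jm)$ time.

Draw a fresh chain $S_j=X_0\supseteq X_1\supseteq\dots\supseteq X_h=\emptyset$, keeping each element with probability $1/2$ at each step. With high probability $h=O(L)$. For $i=h-1,\dots,0$, we make every $X_i$-envelope affine or infinite on $I_t$, assuming this already holds for $X_{i+1}$.

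We use the sampling argument of [CS89]. For fixed $u,t$, only $O(n^2)$ different sets of indices arise as the lines passing strictly below a point. With high probability, for all $u,t,i$, each such set that misses $X_{i+1}$ has $O(L)$ members in $X_i$.

A line that passes below the affine $X_{i+1}$-envelope somewhere in $I_t$ does so near one of the two ends. Hence the $X_i$-envelope has $O(L)$ pieces on $I_t$. If the $X_{i+1}$-envelope is infinite, the same conclusion follows by considering the set of all lines.

Now use the chord method [ES76]. For every $u$ whose first and last lines differ, compute their intersection. Binary search until none of these points lies in $I_t$. Each of these envelopes has then lost its first or its last line. So $O(L)$ repetitions finish the step for $X_i$.

Altogether there are polylogarithmically many rounds of queries. Each round costs one call to (F5) and $\tilde O(|S_{j+1}|2^jm)=\tilde O(mn)$ further time.

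For the space bound, process the targets $t$ one at a time between calls to (F5). Recompute the list of search points for $t$, and keep only its next query. This needs $O(1)$ stored numbers per target, in addition to the $O(n\log n)$ numbers describing the intervals $I_t^j$. ∎

### 5.3 Recovering the solution

Whenever the line $A_j(t,t)$ on $I_t^j$ has slope less than 1, record its fixed point. The line is the map of a closed walk at $t$, so the fixed point is an upper bound on $x_t^*$. We show that these bounds include an exact one on every cycle of $\mathcal C$.

Define $k_0=1$ and $k_{j+1}=2k_j-\lfloor k_j/L\rfloor$. For $j\le L$,

$$2^j\ge k_j\ge(2-1/L)^j\ge2^{j-1}.$$

In particular $k_L\ge n$. With high probability, for every $j$, the set $S_j$ meets:

- every run of $\lfloor k_j/L\rfloor+1$ consecutive distinct vertices on a cycle of $\mathcal C$;
- every cycle of $\mathcal C$ with at least $2^j/4$ vertices.

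Assume both properties hold.

**Claim.** Let $P$ be a subpath of a cycle of $\mathcal C$, possibly empty or the whole cycle. Suppose it runs from $u$ to $t\in S_j$ and has at most $k_j$ edges. Then $A_j(u,t)\le f_P$ immediately to the right of $x_t^*$.

*Proof.* This is clear for $j=0$. For the step to $j+1$, split $P=P_1P_2$ at a vertex $w\in S_j$ so that both subpaths have at most $k_j$ edges. If $|P|\le k_j$, take $w=t$. Otherwise there are $2k_j-|P|+1\ge\lfloor k_j/L\rfloor+1$ consecutive positions at which to split, and one of them lies in $S_j$.

By induction, $A_j(w,t)(\xi)\le f_{P_2}(\xi)$. Since $P_2$ is tight, the right side tends to $x_w^*<b_w^j$ as $\xi$ decreases to $x_t^*$. Thus $w$ takes part in the minimum (3). Monotonicity and the induction hypothesis for $P_1$ give the claim. ∎

For $C\in\mathcal C$, take the least $j$ with $k_j\ge|C|$. Then $|C|\ge2^j/4$, so $C$ contains some $t\in S_j$. Immediately to the right of $x_t^*$,

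$$x_t^*\le A_j(t,t)(\xi)\le f_C(\xi).$$

The map $f_C$ fixes $x_t^*$ and has slope less than 1. The same therefore holds for the line $A_j(t,t)$, so we record $x_t^*$ exactly.

For a discounted DMDP, $x^*$ is the unique solution of $x_u=\min_{e=uv}f_e(x_v)$. Checking this equation, and restarting on failure, makes the algorithm Las Vegas. This proves Theorem 2. ∎

## 6. Discounted all-pairs shortest paths

*Proof of Theorem 3.* Solve the DMDP induced by each strong component that contains an edge, and call the resulting values $\hat x$. This takes $\tilde O(mn)$ expected time by Theorem 2. For a uniform discount it takes deterministic time $O(mn)$ by [MTZ10]. On edges inside components,

$$\bar c_{uv}:=c_{uv}+\gamma_{uv}\hat x_v-\hat x_u\ge0.$$

Fix a target $t$ and process the components in reverse topological order. For $u$ in the current component $Q$, let $\beta_u$ be the minimum of $f_e(\delta(v,t))$ over edges $e=uv$ leaving $Q$. Include $0$ in this minimum if $u=t$. If $Q$ has no edge, or all $\beta_u$ are infinite, then $\delta(\cdot,t)=\beta$ on $Q$.

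Otherwise $\delta(\cdot,t)$ is finite on $Q$. It satisfies the inequalities (1) inside $Q$ and the bounds $x\le\beta$. Chaining these inequalities along a walk shows that every such solution is at most $\delta(\cdot,t)$. Thus $\delta(\cdot,t)$ is the greatest such solution. It is at most $\hat x$, the greatest solution without the bounds.

Consequently $z=\hat x-\delta(\cdot,t)$ is the least vector satisfying

$$z_u\ge\max\{0,\hat x_u-\beta_u\},\qquad z_u\ge\gamma_{uv}z_v-\bar c_{uv}.$$

We compute it by the variant of Dijkstra's algorithm used for DMDPs in [DKNV23], where the idea is credited to Madani. Initialize the labels by the first bound. Repeatedly finalize the largest remaining label and relax the edges entering its vertex.

The labels are always lower bounds on $z$. Since $\gamma_e\zeta-\bar c_e\le\zeta$ for $\zeta\ge0$, a finalized label never needs to increase. The final labels therefore satisfy all the inequalities and equal $z$.

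This takes $O(m+n\log n)$ time per target. ∎
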